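\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\P{\mathbb P}
\def\E{\mathbb E}
\def\bP{\mathbf P}
\def\bE{\mathbf E}
\def\LL{\mathcal L}
\def\EE{\mathcal E}
\def\BB{\mathcal B}
\def\AA{\mathcal A}
\def\NN{\mathcal N}
\def\II{\mathcal I}
\def\RR{\mathcal R}
\def\VV{\mathcal V}
\def\half{\tfrac12}
\def\eps{\varepsilon}
\def\one{\mathbf 1}
\def\gs{\mathsf g}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\ord}{ord}

\begin{document}
\title[Integral means spectrum on the critical line]{Integral Means Spectrum for the Riemann Zeta Function on the Critical Line}
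\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Duplantier, Gayrard and Saksman showed that the random Euler product has the complex integral means spectrum that Kraetzer and Binder had conjectured for conformal maps. We prove that the Riemann zeta function itself has this spectrum on typical unit intervals of the critical line, for every complex exponent $\beta$ with $\Re\beta\ge0$ and with no hypothesis on the zeros. We determine the integral means up to bounded factors inside, on and outside the freezing circle $|\beta|=2$. The associated Gibbs measure is replica symmetric for $|\beta|\le2$ and has one-step replica symmetry breaking for $|\beta|>2$. We also find the order of magnitude of the complex moments of $\zeta$ for $|\beta|<68/33$. The proofs rest on a weighted zero-density estimate and on a harmonic majorant, which bounds the effect of the zeros lying in a strip around the critical line.
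\end{abstract}
\maketitle

\section{Introduction}

\subsection{Integral means spectrum and the Kraetzer conjecture}
Let $F$ be analytic in the unit disc, with zero-free derivative. Its integral means spectrum at $\beta\in\mathbb C$ is the exponent of growth of $\int|F'(re^{i\theta})^\beta|\,d\theta$ as $r\to1$. Kraetzer \cite{Kr} conjectured for real $\beta$, and Binder \cite{Bin} for complex $\beta$, that the supremum of this exponent over bounded univalent $F$ is
\[
f(\beta)=\begin{cases}\frac14|\beta|^2,&|\beta|\le2,\\ |\beta|-1,&|\beta|\ge2.\end{cases}
\]
Duplantier, Gayrard and Saksman \cite{DGS} proved that $f$ is almost surely the spectrum of the primitive of the random zeta function $\prod_p(1-U_pp^{-s})^{-1}$, as $\Re s\downarrow\frac12$. Here the $U_p$ are independent and uniform on the unit circle. They also showed that this primitive is not injective. The conjecture has since been disproved \cite{OAI}, and by \cite{BIPS} no bounded univalent function attains $f(\beta)$ at a real $\beta$ with $0<|\beta|<2$. The arithmetic side of the question remains: is $f$ the complex spectrum of the actual zeta function?

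\subsection{Relation to the Riemann $\zeta$-function and to the Random Energy Model}
Define $\log\zeta(\frac12+it)$ by horizontal continuation from $+\infty$, disregarding the ordinates of zeros, and put $\zeta^\beta=\exp(\beta\log\zeta)$. Let $\tau$ be uniform on $[T,2T]$ and
\[
\II_T(\beta)=\int_0^1\big|\zeta(\half+i\tau+ih)^\beta\big|\,dh .
\]
For real $\beta>0$, Fyodorov, Hiary and Keating \cite{FHK,FK} predicted that $\II_T(\beta)$ freezes at $\beta=2$, like the partition function of Derrida's Random Energy Model (REM) \cite{De}. Arguin, Ouimet and Radziwi\l\l\ \cite{AOR} proved that $\II_T(\beta)=(\log T)^{f(\beta)+o(1)}$ with high probability. Upper bounds of the expected order are due to Harper \cite{Ha2} for $\beta=2$ and to Arguin and Bailey \cite{AB} for $\beta\ne2$. Arguin, Bourgade and Radziwi\l\l\ \cite{ABR1,ABR2} determined $\max_h|\zeta|$ up to bounded factors. Arguin and Tai \cite{AT} asked whether $\zeta$ is a spin glass with one-step replica symmetry breaking, and proved this for a random model. Ouimet \cite{Ou1,Ou2} has recently studied the Gibbs measure for a model, and for $\zeta$ on expanding intervals near the line.

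In the random model, non-real exponents reduce to real ones by rotating the $U_p$. The function $\zeta$ has no such symmetry. A non-real exponent brings in $\arg\zeta(\frac12+it)=\pi S(t)$, which counts zeros and is not controlled by the moments of $|\zeta|$. Under the Riemann hypothesis, Najnudel \cite{Na1,Na2} found the first order of the maximum of $S$ on unit intervals and bounded its exponential moments, and Inoue \cite{In} sharpened the moment bound. The unconditional bounds for complex moments in \cite{IL,In} concern small exponents.

\subsection{Statement of main results}
We write $Z_T\asymp_\P a_T$ if for every $\eps>0$ there is $C$ such that $\P(C^{-1}\le Z_T/a_T\le C)\ge1-\eps$ for all large $T$. All our results are unconditional.

\begin{theorem}\label{th:main}
For every $\beta\in\mathbb C$ with $\Re\beta\ge0$,
\[
\II_T(\beta)\asymp_\P
\begin{cases}
(\log T)^{|\beta|^2/4},&|\beta|<2,\\
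(\log T)\,(\log\log T)^{-1/2},&|\beta|=2,\\
(\log T)^{|\beta|-1}(\log\log T)^{-3|\beta|/4},&|\beta|>2.
\end{cases}
\]
In particular, $\log\II_T(\beta)/\log\log T\to f(\beta)$ in probability.
\end{theorem}

To our knowledge, even the last assertion was not known for any non-real $\beta$. Our second result gives the order of magnitude predicted by the random matrix model of Keating and Snaith \cite{KS}, in a range containing the whole parabolic part of the spectrum.

\begin{theorem}\label{th:mom}
If $\Re\beta\ge0$ and $|\beta|<68/33$, then
\[
\frac1T\int_T^{2T}\big|\zeta(\half+it)^\beta\big|\,dt\asymp_\beta(\log T)^{|\beta|^2/4}.
\]
The lower bound holds for all $\beta$ with $\Re\beta\ge0$.
\end{theorem}

For real $0\le\beta\le4$ the upper bound is the theorem of Heap, Radziwi\l\l\ and Soundararajan \cite{HRS}. Imaginary exponents give $\int_T^{2T}e^{2\pi kS(t)}dt\asymp T(\log T)^{k^2}$ for real $|k|<34/33$.

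The third result describes where the integral means are concentrated. Sample $h,h'\in[0,1]$ independently from the Gibbs measure $|\zeta(\frac12+i\tau+ih)^\beta|\,dh/\II_T(\beta)$. Let $\nu_T$ be the law, given $\tau$, of the \emph{overlap} $\min\{1,\log|h-h'|^{-1}/\log\log T\}$.

\begin{theorem}\label{th:rsb}
Let $\Re\beta\ge0$.
\begin{itemize}
\item[(i)] If $|\beta|\le2$, then $\nu_T\to\delta_0$ in probability.
\item[(ii)] If $|\beta|>2$, then every subsequential limit in law of $\nu_T$ has the form $(1-\mathsf w)\delta_0+\mathsf w\delta_1$, with $0<\mathsf w<1$ almost surely.
\end{itemize}
\end{theorem}

Thus $\zeta$ has one-step replica symmetry breaking on the critical line. This appears to be new for real $\beta$ as well.

\begin{remark}
Some restriction on $\Re\beta$ is necessary: $\II_T(\beta)=\infty$ if $\Re\beta\le-1$ and the interval contains a zero, and for $-1<\Re\beta<0$ finiteness depends on the multiplicities of the zeros. We do not prove convergence in law in Theorem \ref{th:main}, nor the value $\E\mathsf w=1-2/|\beta|$ predicted by the REM.
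\end{remark}

The proofs balance two constants. Suppose that the zeros near height $t$ lie within $L/\log T$ of the line. We show that they raise $\Re(\omega\log\zeta)$ above its Euler product approximation by at most $(\frac12+o(1))L$, in every direction $\omega$ with $|\omega|=1$ and $\Re\omega\ge0$. We also show that the supposition fails with probability $O(e^{-cL})$ for any $c<34/33$, even when $t$ is weighted by the square of a short Dirichlet polynomial. The zeros are therefore harmless for $|\beta|<2c$. Passing the freezing point needs $c>1$, that is, a mollifier longer than $T^{1/2}$, and for this we use the mean value theorem of Bettin, Chandee and Radziwi\l\l\ \cite{BCR}.

Several ingredients have well-known sources. The treatment of zeros follows Selberg \cite{Se}. Majorants on the line were used under the Riemann hypothesis in \cite{GG,CS,CCM}. Stopping the Euler product at the first bad scale is Harper's idea \cite{Ha1}. The barrier method goes back to Bramson \cite{Br}, and its implementation by Dirichlet polynomials to \cite{ABR1,ABR2}.

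Section \ref{S2} states the approximation of $\log\zeta$ that we need, and proves two probability estimates. The approximation is established in Section \ref{S3}. Theorems \ref{th:main} and \ref{th:mom} are proved in Section \ref{S4}, and Theorem \ref{th:rsb} in Section \ref{S5}.

\section{Preliminaries}\label{S2}

\subsection{Notations and preliminary observations}
The case $\beta=0$ is trivial, so we write $\beta=\lambda\omega$ with $\lambda>0$, $|\omega|=1$ and $\Re\omega\ge0$. Throughout, $T$ is large and
\[
\LL=\log T,\qquad n=\lfloor\log\LL\rfloor,\qquad r_j=\min(j,n-j),\qquad X(t)=\Re\big(\omega\log\zeta(\half+it)\big).
\]
Thus $|\zeta^\beta|=e^{\lambda X}$. Constants may depend on $\beta$. The symbols $\P,\E$ refer to $\tau$, and $\bP,\bE$ refer to the $U_p$ and other auxiliary variables.

A \emph{polynomial} is a finite sum $A(t)=\sum a_rr^{-it}$ over positive rationals $r$. It has \emph{height} at most $N$ if each $r=m/m'$ that occurs has $mm'\le N$. Under $\bE$ we replace $p^{-it}$ by $U_p$, so that $\|A\|^2:=\sum|a_r|^2=\bE|A|^2$. The frequencies $\log r$ are $N^{-2}$-separated. Hence, by \cite{MV}, for height at most $T^{1/3}$ and an interval $I$ of length $\asymp T$,
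\begin{equation}\label{mv}
\frac1{|I|}\int_I|A(t)|^2dt=\big(1+O(T^{-1/3})\big)\|A\|^2 .
\end{equation}
A small $\eta\in(0,\frac1{10})$ will be fixed below. We say that $\EE\subset[T/2,3T]$ has \emph{weight} at most $\mathfrak w$ if
\[
\frac1T\int_\EE|A(t)|^2dt\le\mathfrak w\|A\|^2\qquad\text{for every $A$ of height at most $T^\eta$.}
\]
By \eqref{mv}, the whole interval has weight $O(1)$.

We use the multiscale decomposition
\[
Y_j(t)=\Re\Big(\omega\sum_{e^{j-1}<\log p\le e^j}\big(p^{-1/2-it}+\half p^{-1-2it}\big)\Big),\qquad S_k=\sum_{j=1}^kY_j .
\]
Under $\bP$, different blocks are independent, and each is a sum of independent centred terms of size $O(p^{-1/2})$. The prime number theorem gives, for $0<|h|\le1$,
\begin{equation}\label{cov}
\begin{gathered}
\bE Y_j(t)^2=\half+O(e^{-j}),\qquad \bE\,Y_j(t)Y_j(t+h)\ll e^{-j}/|h|,\\
\bE\big(Y_j(t+h)-Y_j(t)\big)^2\ll e^{2j}h^2 .
\end{gathered}
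\end{equation}

The following proposition contains all that we need to know about $\zeta$.

\begin{proposition}\label{pr:approx}
Let $1<c<34/33$ and $\kappa>1/2$. There are constants $\eta,K,L_0$ and sets $\EE_L\subset[T/2,3T]$, indexed by the integers $L_0\le L\le\LL$, with the following properties. Put $a=L/\LL$ and $k=k(L)=\lceil\log(K\LL/L)\rceil$.
\begin{itemize}
\item[(i)] $\EE_L$ has weight $O(e^{-cL})$, and it is empty for $L=\lfloor\LL\rfloor$.
\item[(ii)] If $t\in[T/2,3T]\setminus\EE_L$, then $|Y_k(t+h)|\le L^{3/4}$ for $|h|\le e^{-k}$, and
\begin{equation}\label{approx}
\sup_{|t'-t|\le a}X(t')\le S_k(t)+\kappa L,\qquad \frac1{2a}\int_{t-a}^{t+a}X(t')\,dt'\ge S_k(t)-O(L).
\end{equation}
\end{itemize}
\end{proposition}

We may enlarge $L_0$, and so we may assume that $n-k(L)=\log L+O(1)$ always exceeds any given constant. Let $L(t)$ be the least $L\ge L_0$ such that $t\notin\EE_{L'}$ for all $L'\ge L$. Then $\{L(t)=L\}$ has weight $O(e^{-cL})$, since it lies in $\EE_{L-1}$ when $L>L_0$.

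Put $R_j=e^{4(n-j)/5}$. Call $t$ \emph{$k$-regular} if $|Y_j(t+h)|\le R_j$ for all $j\le k$ and $|h|\le e^{-j}$. If $L(t)\le L$, then $t$ is $k(L)$-regular. Indeed, apart from $O(1)$ initial blocks, which are bounded, each $j\le k(L)$ equals $k(L')$ for some $L'$ with $L\le L'\le e^2Ke^{n-j}$.

\subsection{Key probability estimates}
We state two lemmas and then prove them. The first collects ballot estimates.

\begin{lemma}\label{le:ballot}
Let $w_0=0,w_1,\dots,w_m$ be the partial sums of independent centred variables with sixth moments at most $C_0$, any $i$ consecutive of which have total variance at least $i/2-C_0$. Let $b_0\ge0$ and $|b_i-b_{i'}|\le C_0|i-i'|^{1/4}$. For $x\ge0$ put
\[
\AA=\{w_i\le b_i\text{ for all }i\le m\},\qquad\AA_x=\AA\cap\{x\le b_m-w_m\le x+1\},
\]
and let $d_i=\min(i,m-i)$. Then, for $i_0\ge1$ and with constants depending only on $C_0$,
\begin{align}
\bP(\AA)&\ll(1+b_0)m^{-1/2},\label{b1}\\
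\bP(\AA_x)&\ll(1+b_0)(1+x)m^{-3/2},\label{b2}\\
\bP(\AA,\ \exists i\ge i_0:\ b_i-w_i\le C_0i^{1/7})&\ll i_0^{-1/14}(1+b_0)m^{-1/2},\label{b3}\\
\bP(\AA_x,\ \exists i:\ d_i\ge i_0,\ b_i-w_i\le C_0d_i^{1/7})&\ll i_0^{-1/14}(1+b_0)(1+x)m^{-3/2}.\label{b4}
\end{align}
\end{lemma}

The second lemma turns averages over a set of small weight into probabilities for a random walk. By a \emph{shift} of $Y_j$ we mean a function $Y_j(t+\theta)$ with $|\theta|\le1$.

\begin{lemma}\label{le:transfer}
Let $n-k$ exceed a sufficiently large constant. For $j\le k$, let $Z_j$ be a shift of $Y_j$, and let $\Theta_j$ be a combination of at most three shifts of $Y_j$ with bounded real coefficients. Let $\EE$ be a set of weight at most $\mathfrak w$, on which all the shifts of $Y_j$ involved are bounded by $R_j$, for each $j$. Then, for Borel $E\subset\R^k$,
\[
\frac1T\int_\EE e^{\sum_j\Theta_j}\one_E(Z_1,\dots,Z_k)\,dt\ll\mathfrak w\exp\Big(\frac12\sum_j\bE\Theta_j^2\Big)\,\bP\big((u_1,\dots,u_k)\in E^+\big).
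\]
Here $E^+$ is an $O(1)$-neighbourhood of $E$ in the $\ell^1$ norm. The $u_j$ are independent variables, not depending on $E$, with mean $\bE Z_j\Theta_j+O(r_j^{-2})$, variance $\frac12+O(r_j^{-2})$ and bounded sixth moments.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{le:ballot}]
For \eqref{b1} we use an idea from \cite{DSW}. We may assume that $m$ is large and that $b_i=y+C_0i^{1/4}$, where $y=1+b_0$. Let $\nu$ be the first time at which $w_i>b_i$, and let $p_i=\bP(\nu>i)$. By the moment bound, the steps $\xi_i$ satisfy $\sum_i\bE[\xi_i;\xi_i>i^{1/4}]=O(1)$. Optional stopping therefore gives
\[
\bE[b_m-w_m;\nu>m]=b_mp_m+\bE[w_\nu;\nu\le m]\ll y+\bE\min(\nu,m)^{1/4}\ll y+\sum_{1\le i<m}i^{-3/4}p_i .
\]
Both $(-w_m)_+$ and $\one_{\nu>m}$ decrease in each step. By Harris' inequality, the left side is at least $p_m\bE(-w_m)_+\gg p_m\sqrt m$. Thus $\sqrt m\,p_m\ll y+\sum_{i<m}i^{-5/4}\sqrt i\,p_i$, and Gr\"onwall's inequality gives \eqref{b1}.

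On $\AA_x$ we have $w_{m-i}-w_m\le x+1+C_0i^{1/4}$. Apply \eqref{b1} to the first third of the steps, and to the last third reversed. Given these steps, the sum of the middle third lies in a prescribed unit interval with probability $O(m^{-1/2})$, by the Berry--Esseen theorem. This proves \eqref{b2}.

Finally, split the walk at time $i$ and sum over unit intervals for $b_i-w_i\in[0,v]$, where $v\ge1$. By \eqref{b1} and \eqref{b2}, the events $\AA$ and $\AA_x$, intersected with $\{b_i-w_i\le v\}$, have probabilities at most a constant times
\[
(1+b_0)v^3i^{-3/2}(m-i+1)^{-1/2}\quad\text{and}\quad(1+b_0)(1+x)v^3i^{-3/2}(m-i+1)^{-3/2}.
\]
Summing over $i$ gives \eqref{b3} and \eqref{b4}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{le:transfer}]
Fix an even real Schwartz function $\phi(x)=\int_{-1}^1\hat\phi(s)e^{isx}ds$ with $\int\phi^2=1$. Put $\Delta_j=e^{r_j/20}$ and $D_j=\lceil e^{9(n-j)/10}\rceil$. For $u\in\R$ let
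\[
\psi_{j,u}=e^{\Theta_j/2}\Delta_j^{1/2}\phi\big(\Delta_j(Z_j-u)\big)=\Delta_j^{1/2}\int_{-1}^1\hat\phi(s)e^{-is\Delta_ju}\exp\big(\half\Theta_j+is\Delta_jZ_j\big)ds .
\]
Define $A_{j,u}$ by replacing the last exponential with its Taylor polynomial of degree $D_j$. The product $\prod_{j\le k}A_{j,u_j}$ has height at most $\exp(2\sum_je^jD_j)\le T^\eta$.

Let $N=|\Theta_j|+\Delta_j|Z_j|$. Then $|A_{j,u}-\psi_{j,u}|\ll\Delta_j^{1/2}\sum_{m>D_j}N^m/m!$. If the shifts are bounded by $R_j$, then $N\ll\Delta_jR_j$, so $N\le e^{-3}D_j$. In the random model, Hoeffding's inequality gives $(\bE N^{4m})^{1/4}\le(C\Delta_j\sqrt m)^m$, and $D_j$ is much larger than $\Delta_j^2$. Consequently
\begin{equation}\label{trunc}
|A_{j,u}-\psi_{j,u}|\le e^{-D_j}\ \text{ if the shifts are at most }R_j,\qquad\bE|A_{j,u}-\psi_{j,u}|^4\le e^{-4D_j}.
\end{equation}

The integral of $\psi_{j,u}^2$ over $|u-Z_j|\le C\Delta_j^{-1/2}$ is $e^{\Theta_j}(1-O(C^{-2}\Delta_j^{-1}))$, and $\sum_j\Delta_j^{-1/2}=O(1)$. Fix $C$ large. On $\EE$ we have $|\Theta_j|\ll R_j$, so \eqref{trunc} gives
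\[
e^{\sum\Theta_j}\one_E(Z)\le2\int_{E^+}\prod_j|A_{j,u_j}|^2\,\one_{|u_j|\le2R_j}\,du .
\]
Integrate over $\EE$, and use the definition of weight and the independence of the blocks. The left side in the lemma is then at most $2\mathfrak w\,(\bigotimes_j\mu_j)(E^+)$, where, by \eqref{trunc}, we may take
\[
\mu_j(du)=\big(\bE\psi_{j,u}^2+e^{-D_j/2}\one_{|u|\le2R_j}\big)du .
\]

We let $u_j$ have law $\mu_j/\mu_j(\R)$. The second term of $\mu_j$ contributes $O(r_j^{-2})$ to each moment of order at most six. The first term is $\bE e^{\Theta_j}$ times the law of a sum of two independent variables: $Z_j$ under the measure tilted by $e^{\Theta_j}$, and a centred noise with moments $O(\Delta_j^{-1})$. The tilt preserves independence over primes. Expanding to second order at each prime, we find that $\log\bE e^{\Theta_j}$, the tilted mean and the tilted variance equal $\frac12\bE\Theta_j^2$, $\bE Z_j\Theta_j$ and $\bE Z_j^2$, up to $O(\sum_{\log p>e^{j-1}}p^{-3/2})=O(r_j^{-2})$. Hoeffding's inequality bounds the sixth moment. As $\sum r_j^{-2}=O(1)$, the lemma follows.
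\end{proof}

\section{Zeros off the line: proof of Proposition \ref{pr:approx}}\label{S3}

\subsection{A weighted zero-density estimate}
We first bound the effect of multiplying an arbitrary polynomial by a sum over primes.

\begin{lemma}\label{le:mult}
Let $\Xi\ge1$, $\varpi_p=\min(1,\Xi\log p/\LL)$, $Q=\sum_{p\le T}c_pp^{-it}$ and $\VV=\sum|c_p|^2/\varpi_p$. If $A$ has height at most $T$, then
\[
\|Q^mA\|^2\le\big(4\VV(\Xi+m)\big)^m\|A\|^2,\qquad\bE|e^QA|^2\ll e^{O(\VV+\sqrt{\VV\Xi})}\|A\|^2 .
\]
\end{lemma}

\begin{proof}
Let $\deg r=\sum_p|\ord_pr|\,\varpi_p$. For $i<m$, both $B=Q^iA=\sum b_rr^{-it}$ and $QB$ are supported on $\deg r\le d:=\Xi+m$. Split the coefficient $\sum_pc_pb_{r/p}$ of $QB$ according as $\ord_pr>0$ or $\ord_p(r/p)<0$. By Cauchy--Schwarz, the squared moduli of the two parts are at most
\[
d\sum_p\frac{|c_p|^2}{\varpi_p}|b_{r/p}|^2\qquad\text{and}\qquad\VV\sum_{p:\ \ord_p(r/p)<0}\varpi_p|b_{r/p}|^2 .
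\]
Each of these sums over $r$ to at most $d\VV\|B\|^2$. Hence $\|QB\|^2\le4d\VV\|B\|^2$, which gives the first bound. The second follows by summing the exponential series.
\end{proof}

\begin{lemma}\label{le:density}
Let $c<34/33$. There are $\eta,\eps>0$ such that the following holds for $1\le L\le\LL$. The set $\mathcal Z_L$ of those $t\in[T/2,3T]$ for which $\zeta$ has a zero $\frac12+it+(x+iy)/\LL$ with $x>L$ and $|y|\le e^{\eps x}$ has weight $O(e^{-cL})$.
\end{lemma}

\begin{proof}
Choose $c<c'<2\theta_1<2\theta_2<34/33$. Take a compactly supported Gevrey function $F:\R\to[0,1]$ with $F=1$ on $[0,\theta_1]$, $F=0$ on $[\theta_2,\infty)$, and
\[
F(v)=\int\hat F(u)e^{-iuv}du,\qquad\hat F(u)\ll e^{-|u|^{2/3}}.
\]
Put $M(s)=\sum_d\mu(d)F(\log d/\LL)d^{-s}$. Let $A=\sum a_rr^{-it}$ have height at most $T^\eta$ and $\|A\|=1$. Then $\sum|a_r|\le T^\eta$.

\smallskip\noindent\emph{Step 1: the critical line.} We claim that
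\begin{equation}\label{line}
\int_{T/4}^{4T}|(\zeta M)(\half+it)A(t)|^2dt\ll T .
\end{equation}
We use \cite[Theorem 1]{BCR}. Let $\varphi$ be smooth and supported in $[1,2]$, and let $B(s)=\sum_{d\le N}b_dd^{-s}$ with $b_d\ll d^\epsilon$, $N=T^\theta$ and $\theta<17/33$. Then
\begin{multline*}
\int|(\zeta B)(\half+it)|^2\varphi(t/T)\,dt=\sum_{d,e}\frac{b_d\overline{b_e}}{[d,e]}\int\Big(\log\frac{t(d,e)^2}{2\pi de}+2\gamma_0\Big)\varphi(t/T)\,dt\\
+O\big(T^{3/20+\epsilon}N^{33/20}+T^{1/3+\epsilon}\big),
\end{multline*}
where $\gamma_0$ is Euler's constant. By polarization, the formula holds for a pair $B_1,B_2$. Expand $|A|^2$ into terms $(m/m')^{-it}$ with $mm'\le T^{2\eta}$, and apply it to $B_1=Mm^{-s}$ and $B_2=Mm'^{-s}$. The errors are multiplied in total by at most $T^{3\eta}$, so their sum is $O(T)$ if $\eta$ is small.

For the main term, put $\zeta_T(s)=\prod_{p\le T}(1-U_pp^{-s})^{-1}$, and extend $U_d$ completely multiplicatively. Orthogonality gives, for $d,e\le T$,
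\[
\frac1{[d,e]}\Big(\frac{(d,e)^2}{de}\Big)^z=\prod_{p\le T}(1-p^{-1-2z})\cdot\bE\Big[\zeta_T(\half+z)\,\overline{\zeta_T(\half+\bar z)}\,\frac{U_d\overline{U_e}}{\sqrt{de}}\Big].
\]
Write $\log v=\frac1{2\pi i}\oint v^zz^{-2}dz$, over the circle $|z|=1/\LL$. On this circle the product over $p$ is $O(1/\LL)$. We reassemble $|A|^2$, apply Cauchy--Schwarz, and cover $[T/4,4T]$ by boundedly many dilates of $\varphi$. This bounds the left side of \eqref{line} by
\[
O(T)+O(T)\max_{|z|=1/\LL}\bE\big|\zeta_T(\half+z)MA\big|^2,
\]
where, in the random model, $M=\int\hat F(u)\,\zeta_T(\frac12+iu/\LL)^{-1}du$.

With $u_*=2+|u|$ we have $\zeta_T(\frac12+z)/\zeta_T(\frac12+iu/\LL)=\exp(Q+O(\log u_*))$, where $Q$ is a sum over primes with coefficients $c_p\ll p^{-1/2}\min(1,u_*\log p/\LL)$. Apply Lemma \ref{le:mult} with $\Xi=\sqrt{u_*}$. Mertens' estimates give $\VV\ll u_*/\Xi+\log u_*\ll\sqrt{u_*}$. Hence $\bE|e^QA|^2\ll e^{O(\sqrt{u_*})}$. Minkowski's inequality and the decay of $\hat F$ now prove \eqref{line}.

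\smallskip\noindent\emph{Step 2: convexity.} We claim that, for $0\le x\le\LL$,
\begin{equation}\label{off}
\int_{T/3}^{7T/2}\big|(\zeta M)(\half+x/\LL+it)-1\big|^2|A(t)|^2dt\ll Te^{-c'x}.
\end{equation}
Put $\delta=x/\LL$, fix a large $\sigma_1$, and for $T/3\le T_0\le7T/2$ consider
\[
I(\sigma,T_0)=\int_{\Re s=\sigma}\Big|(\zeta M-1)(s)\,\frac{s-1}{s+1}\,e^{(s-iT_0)^2}\sum_ra_rr^{1/2+\delta-s}\Big|^2|ds| .
\]
By the three lines theorem for mean values, $I$ is log-convex in $\sigma\in[\frac12,\sigma_1]$. By \eqref{line} and \eqref{mv}, $\int I(\frac12,T_0)\,dT_0\ll Te^{2\eta x}$. The Dirichlet series of $\zeta M-1$ is supported beyond $T^{\theta_1}$, so $I(\sigma_1,T_0)\ll T^{-2\theta_1(\sigma_1-2)+2\eta(\sigma_1+1)}$. H\"older's inequality in $T_0$ bounds the left side of \eqref{off} by a constant times
\[
T\exp\Big(2\eta x-x\,\frac{2\theta_1(\sigma_1-2)-2\eta(\sigma_1+1)}{\sigma_1-1/2}\Big).
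\]
This gives \eqref{off} when $\sigma_1$ is large and $\eta$ is small.

\smallskip\noindent\emph{Step 3: detecting zeros.} At a zero, $|\zeta M-1|=1$. By subharmonicity on a disc of radius $1/\LL$,
\[
\one_{\mathcal Z_L}(t)\ll\int_{L-1}^{\LL}\int_{|y|\le e^{\eps(x+1)}+1}\big|(\zeta M)(\half+it+(x+iy)/\LL)-1\big|^2dy\,dx .
\]
Multiply by $|A(t)|^2$, integrate in $t$, and apply \eqref{off} to $A(t-y/\LL)$. The result is $O(Te^{-(c'-\eps)L})$, and we take $\eps=\min(c'-c,\frac12)$.
\end{proof}

\subsection{A majorant in a strip}
For $z=x+iy$ put $z^*=-\bar z$, and define
\[
\Psi(z)=\int_0^2\Big(\frac1{2-z}-\frac1{v-z}\Big)dv,\qquad\Psi_\omega(z)=\half\Big(\omega\Psi(z)+\overline{\omega\Psi(z^*)}\Big).
\]
The function $\Psi_\omega$ is holomorphic off $[-2,2]$, real on the imaginary axis, and $O(z^{-2})$ at infinity. Its real part will be the contribution of one zero to $X$.

\begin{lemma}\label{le:major}
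Let $\kappa>1/2$. There are $y_0\ge1$ and a rational function $\RR(z)=O(z^{-2})$, whose poles are simple and lie in $|x|>1$, such that $\frac1{2\pi}\int\Re\RR(iy)\,dy<\kappa$ and
\[
\Re\Psi_\omega\le\Re\RR\quad\text{at the non-real points of}\quad\Omega=\{|x|\le1\}\cup\{|y|\ge\max(y_0,2|x|)\}.
\]
\end{lemma}

\begin{proof}
Fix $1<b<\min(2,2\kappa)$. In the strip $|x|<b$ write $\pi z/2b=\mathsf x+i\mathsf y$, and set
\[
G=\operatorname{artanh}\frac{\cos\mathsf x}{\cosh\mathsf y},\qquad\alpha=\arctan\frac{\cos\mathsf x}{|\sinh\mathsf y|},\qquad H=\Re\sec(\mathsf x+i\mathsf y)=\frac{\sin^2\alpha}{\tanh G}.
\]
Here $G$ is the Green function of the strip with pole at $0$, and $(\frac\pi2-\alpha)\sgn y$ is harmonic. The key inequality is
\begin{equation}\label{key}
|\Im\omega|\,\alpha\le(\Re\omega)\,G+\tfrac\pi2(1-\Re\omega)H .
\end{equation}
Writing $\Re\omega=(1-s^2)/(1+s^2)$ with $0\le s\le1$, it becomes $2s\alpha\le(1-s^2)G+\pi s^2H$. Since $\tanh G\le\sin\alpha$, we have $\pi H\ge\pi\sin\alpha\ge2\alpha$. This settles the case $G\ge\alpha$.

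If $G<\alpha$, then by the arithmetic-geometric mean inequality it suffices to show that $G(\pi H-G)\ge\alpha^2$. As $G\le\pi/2$, we have $G\coth G=1+\sum_{m\ge1}2G^2/(G^2+\pi^2m^2)\ge1+G^2/4$. So it suffices that
\[
\pi\sin^2\alpha\,(1+G^2/4)\ge\alpha^2+G^2 .
\]
This is linear in $G^2$ and holds at $G=0$. It holds at $G=\alpha$ because $(\sin\alpha/\alpha)^2(1+\alpha^2/4)$ decreases on $[0,\pi/2]$ to $4/\pi^2+1/4>2/\pi$. This proves \eqref{key}.

In the strip, $\Re\Psi_\omega$ differs from $(\Re\omega)\log|z|+\frac\pi2(\Im\omega)\sgn y$ by a harmonic function. Therefore
\[
\mathcal H=\Re\Psi_\omega+(\Re\omega)G-(\Im\omega)\,\alpha\sgn y+\tfrac\pi2(1-\Re\omega)H
\]
is harmonic in the strip, and $\mathcal H\ge\Re\Psi_\omega$ by \eqref{key}. Shifting the contour to the left shows that $\int\Psi(iy)\,dy=0$. Also $\int G(iy)\,dy=\pi b$ and $\int H(iy)\,dy=2b$. Hence
\[
\frac1{2\pi}\int\mathcal H(iy)\,dy=\frac b2<\kappa .
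\]

It remains to approximate $\mathcal H$. It is even in $x$, so $\mathcal H=\Re g$ with $g$ holomorphic and real on the imaginary axis. Fix $1<b'<b$. On $|x|\le b'$ the difference $g-\Psi_\omega$ decays exponentially as $|y|\to\infty$. Thus $(4-z^2)g(z)=c_0+O(1/|z|)$, where $c_0=\lim_{z\to\infty}(4-z^2)\Psi_\omega(z)$.

Represent $(4-z^2)g-c_0$ by its Cauchy integral over the lines $x=\pm b'$. This integral converges uniformly on $|x|\le1$. So for any $\delta>0$, a Riemann sum gives a rational function $r$, vanishing at infinity and with simple poles on these lines, such that $|(4-z^2)g-c_0-r|\le\delta$ on $|x|\le1$. Put
\[
\RR(z)=\frac{c_0+r(z)+2\delta}{4-z^2}.
\]
On $|x|\le1$ we have $2\Re\frac1{4-z^2}\ge|4-z^2|^{-1}$, so $\Re\RR\ge\mathcal H$ there. At infinity, $\RR-\Psi_\omega=(2\delta+O(1/|z|))/(4-z^2)$, which has positive real part on $|y|\ge\max(y_0,2|x|)$ if $y_0$ is large. Finally, $\frac1{2\pi}\int\Re\RR(iy)\,dy=b/2+O(\delta)<\kappa$ for small $\delta$.
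\end{proof}

\subsection{Proof of Proposition \ref{pr:approx}}
Take $\eta,\eps$ from Lemma \ref{le:density} and $\RR$ from Lemma \ref{le:major}. Let $\Pi$ consist of the point $2$, the poles of $\RR$ in $x>1$, and the mirror images $v^*$ of its other poles. Put $K'=3+\max_{\Pi}|v|$. We shall choose $K$ large and then $L_0$ large, and we write $o(L)$ for a quantity that these choices make smaller than any prescribed multiple of $L$. Let $P=\exp(e^k)$, so that $K\le a\log P<eK$.

\smallskip\noindent\emph{The exceptional set.} Fix a smooth $V:\R\to[0,1]$, equal to $1$ on $(-\infty,\frac12]$ and to $0$ on $[1,\infty)$. Put $V_m=V(\log m/\log P)$ and
\[
Q_1(t,z)=\sum_{p\le P}\frac{V_pp^{-az}-1}{p^{1/2+it}},\qquad Q_2(t,z)=\sum_{P^{1/e}<p\le P}\frac{p^{-z/\log P}}{p^{1/2+it}}.
\]
Let $\EE_L$ be the union of $\mathcal Z_L$ and the set of $t$ for which $|Q_i(t,z)|>\frac12L^{3/4}$ for some $i\in\{1,2\}$ and $|z|\le K'$.

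For $|z|\le K'+1$ the coefficients of $Q_i$ are $O_K(p^{-1/2}\log p/\log P)$. Apply Lemma \ref{le:mult} with $\Xi=\LL/\log P\le L$ and $m=\lfloor L/(10eK)\rfloor$. Then $P^m\le T^{1/10}$, and $\|Q_i^mA\|^2\le(C_KL)^m\|A\|^2$. By \eqref{mv} and subharmonicity in $z$, the second set has weight $O((4C_KL^{-1/2})^m)=O(e^{-2L})$. For $L=\lfloor\LL\rfloor$ both sets are empty, since the zeros have real part below $1$ and $P=O_K(1)$. This proves (i). The bound for $Y_k$ in (ii) follows from the bound for $Q_2$.

\smallskip\noindent\emph{To the right of the zeros.} Let $t\notin\EE_L$, let $|t'-t|\le a$ with $t'$ not an ordinate, and put $s'=\frac12+it'$. Write the nontrivial zeros as $s'+az_\rho$, where $z_\rho=x_\rho+iy_\rho$. They are symmetric under $z\mapsto z^*$. Since $t\notin\mathcal Z_L$, and for large $L_0$,
\begin{equation}\label{far}
|x_\rho|>1\quad\Longrightarrow\quad|y_\rho|\ge e^{\eps L|x_\rho|/2}\ge\max\big(y_0,\,2K',\,2|x_\rho|,\,e^{eK|x_\rho|}\big).
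\end{equation}
In particular, all $z_\rho$ lie in $\Omega$. Put $\Sigma=\sum_\rho(1+|z_\rho|^2)^{-1}$.

Let $\tilde V(w)=-\int V'(v)e^{wv}dv$, so that $\tilde V(w)\ll|w|^{-2}\max(e^{\Re w/2},e^{\Re w})$. Mellin inversion gives the explicit formula
\[
\frac{\zeta'}{\zeta}(s)=-\sum_m\frac{\Lambda(m)V_m}{m^s}+\frac{\tilde V((1-s)\log P)}{1-s}-\sum_\rho\frac{\tilde V((\rho-s)\log P)}{\rho-s},
\]
where the last sum includes the trivial zeros. Take $s=s'+az$ with $z\in\Pi\cup[2,\infty)$. Then $|z-z_\rho|\gg1+|z_\rho|$. For $x_\rho>1$, \eqref{far} shows that one of the three powers of $|z-z_\rho|$ absorbs the factor $P^{ax_\rho}$. The pole and the trivial zeros are negligible. Hence, with a constant independent of $K$,
\begin{equation}\label{expl}
a\frac{\zeta'}\zeta(s'+az)=-a\sum_m\frac{\Lambda(m)V_m}{m^{s'+az}}+O\big((1+\Sigma)e^{-K(x-1)/2}\big).
\end{equation}
For $z\in\Pi$, the primes contribute a value of $\partial_zQ_1$, which is $O(L^{3/4})$ by Cauchy's estimate. The higher prime powers contribute $O(K)$.

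Let $\xi$ be Riemann's $\xi$-function. Hadamard's product and Stirling's formula give, for $|z|\le K'$,
\begin{equation}\label{had}
\Phi(z):=a\frac{\xi'}\xi(s'+az)=\sum_\rho\frac1{z-z_\rho}=a\frac{\zeta'}\zeta(s'+az)+\frac L2+O(1),
\end{equation}
with the usual symmetric summation. By the symmetry of the zeros, $\Re\Phi(2)=\sum_\rho\Re\frac2{4-z_\rho^2}\gg\Sigma$, because $z_\rho\in\Omega$. Comparing with \eqref{expl} for large $K$, we obtain $\Sigma\ll L$. Therefore
\begin{equation}\label{Phi}
\Phi(v)=\tfrac L2+o(L),\qquad\Phi(v^*)=-\overline{\Phi(v)}=-\tfrac L2+o(L)\qquad(v\in\Pi).
\end{equation}
Next integrate \eqref{expl} over $[2,\infty)$. The resulting sum $\sum_m\Lambda(m)V_mm^{-s'-2a}/\log m$ differs from $\sum_{p\le P}(p^{-1/2-it}+\frac12p^{-1-2it})$ by a value of $Q_1$ and $O_K(1)$. So
\begin{equation}\label{right}
\Re\big(\omega\log\zeta(s'+2a)\big)=S_k(t)+o(L).
\end{equation}

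\smallskip\noindent\emph{Back to the line.} Integrating \eqref{had} over $[0,2]$ gives
\[
\log\zeta(s')=\log\zeta(s'+2a)-2\big(\Phi(2)-\tfrac L2\big)+\sum_\rho\Psi(z_\rho)+O(1).
\]
By \eqref{Phi}, \eqref{right} and the symmetry of the zeros,
\begin{equation}\label{rep}
X(t')=S_k(t)+\sum_\rho\Re\Psi_\omega(z_\rho)+o(L).
\end{equation}
Write $\RR(z)=\sum_vc_v/(v-z)$. Then \eqref{Phi} yields
\[
\sum_\rho\RR(z_\rho)=\sum_vc_v\Phi(v)=\frac L2\sum_vc_v\sgn(\Re v)+o(L)=\frac L{2\pi}\int\RR(iy)\,dy+o(L).
\]
With Lemma \ref{le:major} and \eqref{rep}, this proves the first bound in \eqref{approx}.

On $\Omega$ we also have $|\Psi_\omega(z)|\ll(1+|z|^2)^{-1}+\log^+(1/|z|)$. As $t'$ ranges over $[t-a,t+a]$, only $O(L)$ zeros contribute to the logarithmic term, because $\Sigma\ll L$. Each contributes $O(1)$ on average. So \eqref{rep} also gives the second bound in \eqref{approx}.\qed

\section{Proof of Theorems \ref{th:main} and \ref{th:mom}}\label{S4}

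Fix $c$ and $\kappa$ in Proposition \ref{pr:approx} with $2\kappa<c$. If $\lambda<68/33$, we also arrange that $\lambda\kappa<c$. Put $m_n=n-\frac34\log n$ and $\gamma_n=m_n/n$. The normalization in Theorem \ref{th:main} is comparable to
\[
\NN(\lambda)=e^{\lambda^2n/4}\ \ (\lambda<2),\qquad\NN(2)=e^nn^{-1/2},\qquad\NN(\lambda)=e^{\lambda m_n-n}\ \ (\lambda>2).
\]
Since $(\log x)/x$ decreases for $x\ge e$, we have $n^{k/n}\ll k$, and hence
\begin{equation}\label{slope}
e^{-\gamma_n^2k}k^{-3/2}\ll e^{-k}\qquad(1\le k\le n).
\end{equation}

\subsection{Upper bounds}\label{S41}
For $h\in[0,1]$ and $j\le k(L_0)$, let $h_j$ be $h$ rounded down to a multiple of the largest power of two not exceeding $e^{-j}r_j^{-2}$. These grids are nested. Put
\[
Z_j=Y_j(\tau+h_j),\qquad\tilde S_k(h)=\sum_{j\le k}Z_j,\qquad b_k=y+2\log(1+r_k),
\]
where $y\ge1$. Note that $\tilde S_1(h),\dots,\tilde S_k(h)$ depend on $h$ only through $h_k$. Let $\BB_y$ be the event that $\tilde S_k(h)\le\gamma_nk+b_k$ for all $h\in[0,1]$ and $k\le k(L_0)$ such that $\tau+h$ is $k$-regular.

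We shall apply Lemma \ref{le:transfer} with
\begin{equation}\label{tilt}
\Theta_j=2\gamma Z_j+\lambda'\big(Y_j(\tau+h)-Z_j\big).
\end{equation}
By \eqref{cov}, $\frac12\bE\Theta_j^2=\gamma^2+O(r_j^{-2})$ and $\bE Z_j\Theta_j=\gamma+O(r_j^{-2})$. So the lemma produces a factor $e^{\gamma^2k}$, and replaces $\tilde S_i-\gamma i$ by a walk $w_i$ as in Lemma \ref{le:ballot}, up to a bounded shift in the constraints.

\begin{lemma}\label{le:barrier}
$\P(\BB_y^c)\ll ye^{-y}$.
\end{lemma}

\begin{proof}
If $\BB_y$ fails at $h$, consider the first $k$ at which it does. Then $|Z_j|\le R_j$ for $j\le k$, the barrier holds before time $k$, and $\tilde S_k-\gamma_nk-b_k\in[x,x+1]$ for an integer $x\ge0$. Fix $k$ and $h_k$. Use \eqref{tilt} with $\gamma=\gamma_n$ and $\lambda'=0$, and \eqref{b2} with the barrier raised by $x+O(1)$. The probability of these conditions is
\[
\ll\sum_{x\ge0}e^{-2\gamma_n(\gamma_nk+b_k+x)}e^{\gamma_n^2k}(y+x)k^{-3/2}\ll ye^{-y}e^{-k}(1+r_k)^{-7/2},
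\]
by \eqref{slope}. There are $O(e^kr_k^2)$ values of $h_k$, and the sum over $k$ is bounded.
\end{proof}

\begin{proposition}\label{pr:up}
Let $0<\lambda<c/\kappa$ and $X^*(t)=\sup_{|t'-t|\le1/\LL}X(t')$. There is $\eps>0$ such that, uniformly in $h\in[0,1]$ and $L$,
\begin{align}
\E\big[e^{\lambda X^*(\tau+h)};\,L(\tau+h)=L\big]&\ll e^{-\eps L}e^{\lambda^2n/4},\label{u1}\\
\E\big[e^{\lambda X^*(\tau+h)};\,L(\tau+h)=L,\ \BB_y\big]&\ll_ye^{-\eps L}\NN(\lambda).\label{u2}
\end{align}
\end{proposition}

\begin{proof}
Let $k=k(L)$. The set $\{L(t)=L\}$ has weight $O(e^{-cL})$. Its points are $k$-regular and satisfy $X^*\le S_k+\kappa L$. Take $\gamma=\lambda/2$ and $\lambda'=\lambda$ in \eqref{tilt}, so that $\sum\Theta_j=\lambda S_k$. Lemma \ref{le:transfer} gives the bound $e^{(\lambda\kappa-c)L}e^{\lambda^2k/4}$. This proves \eqref{u1}, and \eqref{u2} for $\lambda<2$.

If $\lambda=2$, then on $\BB_y$ we have $\tilde S_i-i\le b_i$ for $i\le k$. By \eqref{b1} we gain a factor $O_y(k^{-1/2})$, and $e^kk^{-1/2}\ll\NN(2)$.

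If $\lambda>2$, take $\gamma=\gamma_n$ and $\lambda'=\lambda$. Then $\lambda S_k=\sum\Theta_j+(\lambda-2\gamma_n)\tilde S_k$. Split according to $\gamma_nk+b_k-\tilde S_k\in[x,x+1]$, with $x\ge0$. By \eqref{b2} and \eqref{slope}, the expectation is
\[
\ll_ye^{(\lambda\kappa-c)L}e^{\gamma_n^2k}k^{-3/2}\sum_{x\ge0}(1+x)e^{(\lambda-2\gamma_n)(\gamma_nk+b_k-x)}\ll e^{(\lambda\kappa-c)L}e^{\lambda b_k}e^{(\lambda\gamma_n-1)k}.
\]
Here $e^{\lambda b_k}\ll_yL^{O(1)}$ and $e^{(\lambda\gamma_n-1)k}\le\NN(\lambda)$.
\end{proof}

Summing \eqref{u1} over $L$ proves the upper bound in Theorem \ref{th:mom}. Summing \eqref{u2}, and using Lemma \ref{le:barrier} and Markov's inequality, proves the upper bound in Theorem \ref{th:main} for $\lambda<c/\kappa$.

Now fix $2<\lambda_0<c/\kappa$. Summing \eqref{u2} for $\lambda_0$ over $L$, and over a grid of $O(\LL)$ points $h$, gives
\begin{equation}\label{max}
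\P\Big(\sup_{h\in[0,1]}X(\tau+h)>m_n+y',\ \BB_y\Big)\ll_ye^{-\lambda_0y'}.
\end{equation}
Where $X\le m_n+y'$, we have $e^{\lambda X}/\NN(\lambda)\ll_{y'}e^{\lambda_0X}/\NN(\lambda_0)$ for $\lambda>\lambda_0$. This gives the upper bound in Theorem \ref{th:main} for all $\lambda$.

\subsection{Lower bounds}\label{S42}
We use the second moment method. Let $J$ be a large integer, and put
\[
L=\lceil Ke^{J+2}\rceil,\qquad k=k(L),\qquad\ell=k-J,\qquad S=S_k-S_J .
\]
Then $n-J-3\le k\le n-J$. The index $j$ now runs over $J<j\le k$. With $d_i=\min(i,\ell-i)$ we have $J+d_i\le r_{J+i}\le J+d_i+3$. Constants do not depend on $J$ unless indicated, and $o_J(1)$ denotes a quantity that tends to $0$ when $T\to\infty$ and then $J\to\infty$.

\smallskip\noindent\emph{The Gaussian walk.} For $u=(u_j)\in\R^\ell$ put $w_i=\sum_{J<j\le J+i}(u_j-\gamma)$. Let $E$ be the set of $u$ that satisfy $|u_j|\le r_j^{1/20}$ for all $j$, together with the following conditions for all $i\le\ell$:
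\[
\begin{array}{c|c|c|c}
&\gamma&\text{conditions}&\mathfrak p\\ \hline
\lambda<2&\lambda/2&w_i\le B+i^{3/4}&\asymp1\\
\lambda=2&1&w_i\le\min(1,B-i^{1/7})&\asymp\ell^{-1/2}\\
\lambda>2&1-\frac{3\log\ell}{4\ell}&w_i\le\min(1,B-d_i^{1/7}),\ \ w_\ell\ge-1&\asymp\ell^{-3/2}
\end{array}
\]
Here $\mathfrak p$ is the probability of $E$ when the $u_j$ are independent Gaussians of mean $\gamma$ and variance $\frac12$, and $B$ is a large constant.

We check the last column. The first row follows from a union bound. In the other rows, the conditions $w_i\le1$ (together with $w_\ell\ge-1$ in the third row) have probability of the stated order, by the reflection principle and Lemma \ref{le:ballot}. By \eqref{b3} and \eqref{b4}, the conditions involving $B$ remove only a small fraction of this. Finally, condition on one step $u_j$ and delete it. By \eqref{b1} and \eqref{b2}, the conditional probability is at most $O(1+u_j^2)$ times the stated order. Hence the conditions $|u_j|\le r_j^{1/20}$ remove a fraction $o_J(1)$.

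\smallskip\noindent\emph{Local estimates.} Take $\psi_{j,u}$ and $A_{j,u}$ from the proof of Lemma \ref{le:transfer}, with $Z_j=Y_j$ and $\Theta_j=0$. Put $\gs(u)=\pi^{-1/2}e^{-u^2}$ and $\eps_j=e^{-r_j/30}$. For $|u|,|u'|\le r_j^{1/20}$ and $|h|\le1$ we claim that
\begin{gather}
\bE|A_{j,u}|^2=(1+O(\eps_j))\gs(u),\qquad\bE|A_{j,u}|^2(Y_j-u)^2\ll\eps_j\gs(u),\label{l1}\\
\int_{|u'|\le r_j^{1/20}}\bE|A_{j,u}(t)A_{j,u'}(t+h)|^2du'\le(1+O(\eps_j))\gs(u),\label{l2}
\end{gather}
and that, if $e^j|h|$ exceeds a large constant $C_1$,
\begin{equation}\label{l3}
\bE|A_{j,u}(t)A_{j,u'}(t+h)|^2\le\gs(u)\gs(u')\exp O\big(\eps_j+r_j^{1/10}e^{-j}/|h|\big).
\end{equation}
Since $\gs(u)\gg\exp(-r_j^{1/10})$, \eqref{trunc} allows us to replace $A$ by $\psi$.

Now $\bE\,\psi_{j,u}(t)^2\psi_{j,u'}(t+h)^2$ is the density at $(u,u')$ of the pair $(Y_j(t),Y_j(t+h))$ plus independent noise. The characteristic function of the noise is supported in $[-2\Delta_j,2\Delta_j]^2$ and equals $1+O(|s|^2/\Delta_j^2)$. On that square, the characteristic function of the pair is Gaussian up to a factor $1+O(\Delta_j^3\sum_{\log p>e^{j-1}}p^{-3/2})$. By Fourier inversion, the density is within $O(\Delta_j^{-2})$ of the Gaussian density with the covariance \eqref{cov}. This gives \eqref{l3}. The same argument in one variable gives the first part of \eqref{l1}. The second part holds because $\psi_{j,u}^2(Y_j-u)^2\ll\Delta_j^{-1}$, and \eqref{l2} holds because $\int\psi_{j,u'}^2du'=1$.

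\smallskip\noindent\emph{The first two moments.} Define
\[
W(t)=\int_Ee^{2\gamma\sum u_j}\prod_j|A_{j,u_j}(t)|^2du,\qquad\mathfrak m=e^{\gamma^2\ell}\mathfrak p .
\]
By \eqref{mv}, the first two moments of $W$ may be computed in the random model, up to a factor $1+o(1)$. Since $e^{2\gamma u}\gs(u)=e^{\gamma^2}\gs(u-\gamma)$, \eqref{l1} gives $\E W(\tau+h)=(1+o_J(1))\mathfrak m$. If $|h-h'|\ge e^{-J/2}$, then \eqref{l3} gives
\[
\E\,W(\tau+h)W(\tau+h')\le(1+o_J(1))\mathfrak m^2 .
\]

For closer pairs, let $b$ be the least integer in $[0,\ell]$ such that $e^{J+b+1}|h-h'|\ge C_1$, or $b=\ell$ if there is none. The close pairs with a given $b$ have measure $O(e^{-J/2-b})$. Write the second moment as an integral over $(u,u')\in E\times E$. We apply \eqref{l3} for $j>J+b$, at a total cost $\exp O(J^{1/10}+d_b^{1/10})$, and integrate over these $u'_j$. We then take the supremum over the value $x$ of $w_b$ for the walk $u'$, integrate over the remaining $u'_j$ using \eqref{l2}, and finally integrate over $u$. This gives
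\[
\E\,W(\tau+h)W(\tau+h')\ll\mathfrak m^2\,e^{O(J^{1/10}+d_b^{1/10})}e^{\gamma^2b}\,\Gamma_b,\qquad\Gamma_b=\sup_xe^{2\gamma x}\,\frac{\mathfrak p_b(x)}{\mathfrak p}.
\]
Here $x$ ranges over the values of $w_b$ permitted in $E$, and $\mathfrak p_b(x)$ is the probability of the conditions after time $b$, given $w_b=x$. By Lemma \ref{le:ballot}, in the three cases,
\[
\Gamma_b\ll e^{2\gamma b^{3/4}},\qquad\Gamma_b\ll e^{-b^{1/7}}\Big(\frac\ell{\ell-b+1}\Big)^{1/2},\qquad\Gamma_b\ll e^{-d_b^{1/7}}\Big(\frac\ell{\ell-b+1}\Big)^{3/2}.
\]
In the first case $\gamma<1$. In the second, $\ell/(\ell-b+1)\le b+1$. In the third, $e^{-(1-\gamma^2)b}\ll\ell^{-3b/2\ell}$ and $\ell^{(\ell-b)/\ell}\ll\ell-b+1$. So in every case
\[
\sum_be^{-(1-\gamma^2)b+O(d_b^{1/10})}\,\Gamma_b=O(1).
\]
The close pairs therefore contribute $O(e^{-J/2+O(J^{1/10})}\mathfrak m^2)$. For any fixed compact interval $I\subset(0,1)$, Chebyshev's inequality now shows that $\int_IW(\tau+h)\,dh\ge\frac34|I|\mathfrak m$ with probability $1-o_J(1)$.

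\smallskip\noindent\emph{Return to $\zeta$.} Let $W^\circ(t)=0$ for $t\in\EE_L$. For other $t$, define $W^\circ(t)$ like $W(t)$, but integrate only over those $u\in E$ for which $\sum_j|Y_j(t)-u_j|\le1$. As $\sum r_j^{-2}\le1$, the failure of this condition implies $\sum_jr_j^4(Y_j-u_j)^2\ge1$. By Proposition \ref{pr:approx}(i), \eqref{mv} and \eqref{l1},
\[
\E(W-W^\circ)(\tau+h)\ll\Big(e^{-cL}+\sum_jr_j^4\eps_j\Big)\mathfrak m=o_J(1)\,\mathfrak m .
\]
Hence, with probability $1-o_J(1)$,
\begin{equation}\label{Wo}
\int_IW^\circ(\tau+h)\,dh\ge\half|I|\mathfrak m .
\end{equation}

Suppose that $W^\circ(t)\ne0$. Then $|Y_j(t)|\le R_j$ for all $j$, so \eqref{trunc} gives $W^\circ(t)\ll e^{2\gamma S(t)}$. Also $t\notin\EE_L$ and $S_J=O_J(1)$. So \eqref{approx} and Jensen's inequality give
\begin{equation}\label{jensen}
\frac1{2a}\int_{t-a}^{t+a}e^{\lambda X(t')}dt'\gg_Je^{\lambda S(t)},\qquad a=L/\LL .
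\end{equation}
If $\lambda\le2$, then $\lambda=2\gamma$, and \eqref{Wo} and \eqref{jensen} give $\II_T(\beta)\gg_J\mathfrak m\gg_J\NN(\lambda)$. If $\lambda>2$, then by \eqref{Wo} there is $h\in I$ with $W^\circ(\tau+h)\neq0$. At this point $S\ge\gamma\ell-2\ge m_n-O_J(1)$, and so
\begin{equation}\label{peak}
\int_{h-a}^{h+a}e^{\lambda X(\tau+h')}dh'\gg_J\NN(\lambda).
\end{equation}
This completes the proof of Theorem \ref{th:main}.

For the lower bound in Theorem \ref{th:mom}, use the first row of the table with $\gamma=\lambda/2$, for arbitrary $\lambda$. Let $\tau$ be uniform on $[T,2T-1]$, which changes nothing above. The first moment estimates did not use $\gamma<1$. For a fixed large $J$ they give $\E\,\II_T(\beta)\gg\E\int_IW^\circ(\tau+h)\,dh\gg e^{\lambda^2n/4}$, as required.\qed

\section{Replica symmetry breaking: proof of Theorem \ref{th:rsb}}\label{S5}

Let $\BB$ be the intersection of $\BB_y$ with $\{\sup_{h\in[0,1]}X(\tau+h)\le m_n+y'\}$. By Lemma \ref{le:barrier} and \eqref{max}, we can make $\P(\BB)$ close to $1$ by choosing $y$ and then $y'$ large. We fix these, and constants may now depend on them. By Theorem \ref{th:main}, it suffices to compare masses with $\NN(\lambda)$.

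Let $L_1$ be a large integer. Put $k=k(L_1)$, $d_i=\min(i,k-i)$, $n_0=(\log n)^8$ and $\gamma=\min(\lambda/2,1)$. Define $\varrho_i$ and a set of times $\mathcal J$ by
\[
\begin{array}{c|c|c}
&\varrho_i&\mathcal J\\ \hline
\lambda<2&i^{3/4}&[n_0,k]\\
\lambda=2&-i^{1/7}&[n_0,k]\\
\lambda>2&-d_i^{1/7}&[n_0,k-n_0]
\end{array}
\]
Call $h$ \emph{typical} if $L(\tau+h)\le L_1$ and $\tilde S_i(h)\le\gamma i+\varrho_i$ for all $i\in\mathcal J$.

\smallskip\noindent\emph{Atypical points carry little mass.} We claim that
\begin{equation}\label{atyp}
\E\Big[\int_{h\text{ atypical}}e^{\lambda X(\tau+h)}dh;\ \BB\Big]\ll\big(e^{-\eps L_1}+o(1)\big)\NN(\lambda)\qquad(T\to\infty).
\end{equation}
By the observation after \eqref{max}, we may assume that $\lambda<c/\kappa$. The points with $L(\tau+h)>L_1$ are handled by \eqref{u2}. The others are $k$-regular and satisfy $X\le S_k+\kappa L_1$. For them we repeat the proof of Proposition \ref{pr:up} on a set of weight $O(1)$, adding the condition that $\tilde S_i>\gamma i+\varrho_i$ for some $i\in\mathcal J$.

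For $\lambda<2$, the sixth moment bound for $w_i$ gains a factor $\sum_{i\ge n_0}i^{-3/2}$. For $\lambda=2$, the added condition forces $b_i-w_i\ll i^{1/7}$, and we use \eqref{b3} in place of \eqref{b1}. For $\lambda>2$, it forces $b_i-w_i\ll d_i^{1/7}$, and we use \eqref{b4} in place of \eqref{b2}. In each case the gain is $o(1)$, which proves \eqref{atyp}.

\smallskip\noindent\emph{Pairs of typical points.} Constants may now depend on $L_1$. On $\BB$, a typical point satisfies
\[
e^{\lambda X}\ll e^{(\lambda-2\gamma)m_n}e^{2\gamma S_k},\qquad\text{and moreover}\qquad e^{(\lambda-2\gamma)m_n+\gamma^2k}\ll n^{3/2}\NN(\lambda).
\]
For a pair $h,h'$ let $i=\min(k,\lfloor\log|h-h'|^{-1}\rfloor)$. If $i\in\mathcal J$ and $h'$ is typical, then
\[
S_k(\tau+h')\le\big(S_k(\tau+h')-\tilde S_i(h')\big)+\gamma i+\varrho_i .
\]
Apply Lemma \ref{le:transfer} with $E=\R^k$ and
\[
\Theta_j=2\gamma\big(Y_j(\tau+h)+Y_j(\tau+h')-\one_{j\le i}\,Y_j(\tau+h'_j)\big).
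\]
By \eqref{cov}, $\frac12\sum_j\bE\Theta_j^2=\gamma^2i+2\gamma^2(k-i)+O(1)$. The pairs with a given $i$ have measure $O(e^{-i})$. Therefore
\[
\E\Big[\iint_{\substack{h,h'\text{ typical}\\ i\in\mathcal J}}e^{\lambda X(\tau+h)+\lambda X(\tau+h')}dh\,dh';\ \BB\Big]\ll\NN(\lambda)^2\,n^3\sum_{i\in\mathcal J}e^{-(1-\gamma^2)i+2\gamma\varrho_i}.
\]
This is $o(\NN(\lambda)^2)$, because $n_0^{1/7}=(\log n)^{8/7}$.

\smallskip\noindent\emph{Conclusion.} If $i\notin\mathcal J$, then the overlap is $o(1)$, or else $\lambda>2$ and the overlap is $1-o(1)$. Let $T\to\infty$ and then $L_1\to\infty$. We obtain (i), and for $\lambda>2$ we obtain that every limit of $\nu_T$ is supported on $\{0,1\}$.

For $\lambda>2$, apply \eqref{peak} with $I=[\frac15,\frac25]$ and with $I=[\frac35,\frac45]$. By Theorem \ref{th:main}, with probability as close to $1$ as we wish there are two intervals of length $O(1/\LL)$, at distance at least $\frac16$ from each other, whose Gibbs masses are bounded below. Pairs within one of them have overlap $1-o(1)$. Pairs with one point in each have overlap $o(1)$. Hence $0<\mathsf w<1$ almost surely.\qed

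\end{document}
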